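\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\newcommand{\eps}{\varepsilon}
\newcommand{\LAS}{\text{\sc{Las}}}
\newcommand{\PS}{\mathcal{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Face}{\mathbb{F}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\spn}{span}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\begin{document}
\title{\textbf{On Solving the $0/1$ Lasserre Hierarchy\\ in Polynomial Time}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The $k$-th level of the Lasserre/Sum-of-Squares (SoS) hierarchy is a semidefinite program of size $n^{O(k)}$, and algorithms built on it assume that it can be solved in time $n^{O(k)}$. O'Donnell showed that this does not follow from the ellipsoid method. The assumption has since been justified only for special classes of constraints.

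In this paper we remove the need for it in every $0/1$ problem. In polynomial time we compute a face of the relaxation that contains all integral solutions and over which we can optimize in polynomial time. This gives an exactly feasible rational point whose value is at most the integral optimum. It also gives a short certificate for every bound that has an SoS proof of degree $2k$, however large the coefficients of that proof are. In contrast, approximating the value of the original relaxation is equivalent to exact semidefinite feasibility, already for $0/1$ linear programs at a constant level.
\end{abstract}

\section{Introduction}

A \emph{Sum of Squares} (SoS) proof shows that a polynomial is nonnegative on the solutions of a system of inequalities by writing it as a combination of the constraints with sums of squares as multipliers. The proof system is due to Grigoriev and Vorobjov~\cite{GV01}, and its connection with semidefinite programming (SDP) was developed by Parrilo~\cite{Parrilo00} and Lasserre~\cite{Lasserre01}, among others. Proofs of degree $2k$ in $n$ variables are the dual solutions of an SDP of size $n^{O(k)}$, the $k$-th \emph{level} of the Lasserre hierarchy. See~\cite{Laurent03,FKP19} for background.

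Algorithms use the hierarchy in two ways. Some round a solution of the relaxation, as for \textsc{Knapsack}~\cite{KMN11} and \textsc{Max Bisection}~\cite{RT12}. Others rely on the existence of a low-degree proof to conclude that the relaxation certifies a bound~\cite{OZ13}. Lower bounds, starting with those of Grigoriev~\cite{Grigoriev01}, count the levels that a problem needs. At the extreme, Kurpisz, Lepp\"anen and Mastrolilli~\cite{KLM15} determined which formulations keep an integrality gap until the last level but one. Throughout this work the level is the measure of cost, on the understanding that level $k$ takes time $n^{O(k)}$.

O'Donnell~\cite{ODonnell17} pointed out that this understanding lacks a proof. The ellipsoid method satisfies the constraints only approximately, and an approximately feasible point can be far from every feasible one. He gave a bounded system whose degree 2 proofs all need coefficients with exponentially many bits, and asked what happens for $0/1$ variables. Raghavendra and Weitz~\cite{RW17} answered with a $0/1$ system in which an inequality has a degree 2 proof, but no proof with small coefficients below degree $\Omega(\sqrt n)$. Hakoniemi~\cite{Hakoniemi21} gave a $0/1$ system with a degree 2 refutation in which every refutation has exponential bit size.

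The known positive results put conditions on the constraints. The criterion of~\cite{RW17} requires, among other things, that all low-degree polynomials vanishing on the solutions be derivable in low degree. Gribling, Polak and Slot~\cite{GPS23} give algebraic and geometric conditions for the primal problem. Further classes, coming from tractable constraint languages and from symmetry, are treated in~\cite{BMV25,BMPV25}. Most recently, Mastrolilli~\cite{Mastrolilli26} showed that the relaxation becomes tractable when all low-degree identities of the solution set are added to it, and computed these identities for classes such as systems closed under coordinatewise minimum. In general it is NP-hard to compute them, since $1=0$ is such an identity exactly when there is no solution. To our knowledge, even the following basic task had no polynomial-time algorithm: given a $0/1$ linear program that either is feasible or has an SoS refutation of degree 4, decide which.

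It is important here to separate two goals. One is to compute the value of the relaxation. The other is to obtain what the relaxation is used for: a feasible point that is no more expensive than the integral optimum, and a certified bound that is at least as good as the SoS bound. We show that the two goals have different answers.

\paragraph{Our results.}
The second goal can always be reached. For every $0/1$ problem and every $k$, we compute in time polynomial in the size of the relaxation a list of equations that hold for all integral solutions (Theorem~\ref{th:face}). Either the equations imply $1=0$, or they define a face of the relaxation on which the SDP is strictly feasible after deleting redundant rows and columns. On this face we find near-optimal primal and dual solutions in polynomial time (Theorem~\ref{th:opt}). Nothing is assumed about the constraints, and the level does not increase.

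Consequently, for every feasible problem we find a rational point of the relaxation, satisfying all constraints exactly, whose value is at most the integral optimum (Corollary~\ref{cor:exact}). So every rounding algorithm for a constant level is a polynomial-time algorithm. Similarly, every promise constraint satisfaction problem that is solved by some level is in P (Corollary~\ref{cor:pcsp}).

The added equations come with proofs. Each follows from a short SoS proof that a nonnegative integer is at most $1/2$. Hence SoS becomes automatizable in time $n^{O(k)}$ once it is given a rule for rounding: whenever a refutation of degree $2k$ exists, with arbitrary real coefficients, we find a refutation with rounding of the same degree and of polynomial size (Corollary~\ref{cor:auto}). By~\cite{Hakoniemi21} this is false without an extra rule.

The algorithm works for every SDP. It finds an exact rational solution in time polynomial in the bit size of the shortest one, with no assumption of strict feasibility (Corollary~\ref{cor:sdp}). This extends part of our results to real variables (Corollary~\ref{cor:real}).

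Finally, we determine the complexity of the first goal. Exact semidefinite feasibility, which is not known to be in NP, reduces to distinguishing $0/1$ linear programs refuted at level 2 from those that survive $n^{\alpha}$ levels, for any $\alpha<1/2$ (Theorem~\ref{th:hard}). It follows that the value of a fixed level $k\geq3$ can be approximated in polynomial time if and only if semidefinite feasibility is in P (Corollary~\ref{cor:equiv}). We do not decide whether it is.

Our tools are classical. We use facial reduction~\cite{BW81}, in which one repeatedly finds a vector in the common kernel of all feasible matrices. Such a vector may have no short description. The key point is that an \emph{approximate} kernel vector can be rounded to a short integer vector that lies \emph{exactly} in the kernel for every integral solution. The rounding may cut off fractional points, which does no harm. The closest earlier idea is that of Gr\"otschel, Lov\'asz and Schrijver~\cite[Ch.~6]{GLS88}, who combine the ellipsoid method with Diophantine approximation to find the affine hull of a rational polyhedron. Our argument adapts theirs to the short rational points of a spectrahedron. Lattice reduction has also been used to guess kernels of degenerate SDPs in practice~\cite{MC11,DLM21}. The hardness proof borrows from~\cite{RW17,Hakoniemi21} the idea of imitating real variables by knapsack constraints.

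\section{The Lasserre Hierarchy}

Fix an integer $k\geq 1$. We consider the problem
\begin{equation}\label{eq:problem}
\Prob:\quad \min\{f(x)\mid x\in\{0,1\}^n,\ g_\ell(x)\geq 0 \text{ for } \ell\in[m]\},
\end{equation}
where $f$ and the $g_\ell$ are multilinear polynomials with integer coefficients and degree at most $2k$. An equation is written as two inequalities. The optimum is denoted by $\opt(\Prob)$. Products of polynomials are always reduced using $x_i^2=x_i$.

\paragraph{Polynomials and Moment Matrices.}
Let $\PS_t$ be the family of subsets of $[n]$ of size at most $t$, and let $x^I=\prod_{i\in I}x_i$. We identify a polynomial $h$ of degree at most $2k$ with its vector of coefficients in $\R^r$, where $r=|\PS_{2k}|$. For $y\in\R^r$ we put $L_y(h)=h^\top y$. A point $x\in\{0,1\}^n$ gives the $0/1$ vector $y^x=(x^I)_I$, for which $L_{y^x}(h)=h(x)$.

Let $g_0=1$ and $t_\ell=k-\lceil \deg(g_\ell)/2\rceil$. Let $M$ be the block diagonal matrix, indexed by the pairs $(\ell,I)$ with $0\leq\ell\leq m$ and $I\in\PS_{t_\ell}$, whose entry in row $(\ell,I)$ and column $(\ell,I')$ is the polynomial $g_\ell\, x^{I\cup I'}$. Its order is denoted by $s$. Applying $L_y$ to each entry gives a real matrix $M(y)$, whose blocks are the moment matrix and the localizing matrices of $y$. For a real symmetric matrix $Z$ we write $\ip{Z}{M}=\sum_{i,j}Z_{ij}M_{ij}$. A vector $p\in\R^s$ is a tuple of polynomials $p_0,\dots,p_m$ with $\deg p_\ell\leq t_\ell$, and
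\begin{equation}\label{eq:forms}
p^\top Mp=\sum_{\ell=0}^m g_\ell\, p_\ell^2,\qquad (Mp)_{(\ell,I)}=x^I g_\ell\, p_\ell .
\end{equation}

\begin{definition}
The Lasserre relaxation of $\Prob$ at level\footnote{For problems with linear constraints this is level $k-1$ in the numbering of~\cite{KLM15}.} $k$ is
\[
\LAS_k(\Prob)=\{y\in\R^r\mid y_\varnothing=1,\ M(y)\succeq0\},
\]
and $\val_k(\Prob)$ is the minimum of $L_y(f)$ over this set.
\end{definition}

\begin{definition}
Let $H$ be a finite set of integer polynomials of degree at most $2k$. An \emph{SoS proof} of $h\geq0$ from $H$ is an identity $h=\ip{Z}{M}+e$ with $Z\succeq0$ and $e\in\spn H$. It is \emph{rational} if $h$ and $Z$ are. If $H$ is not mentioned, it is empty. A \emph{refutation} is a proof of $-1\geq0$.
\end{definition}

By~\eqref{eq:forms}, the proofs with $H=\varnothing$ are the usual SoS proofs of degree $2k$. A proof of $h\geq 0$ from $H$ implies $L_y(h)\geq0$ for every $y\in\LAS_k(\Prob)$ orthogonal to $H$. A rational proof can be checked by Gaussian elimination.

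Running times are measured in the bit model. \emph{Polynomial time} means polynomial in $r$, $s$ and the encoding length of the input. Note that $r\leq(n+1)^{2k}$ and $s\leq (m+1)(n+1)^k$.

We need three known facts.

\begin{lemma}\label{lem:small}
For every rational $h$ of degree at most $2k$, a rational SoS proof of $\|h\|_1-h\geq0$ can be written down in polynomial time. In particular, $M(y)\succeq0$ implies $|y_I|\leq y_\varnothing$ for all $I$.
\end{lemma}
\begin{proof}
Write $x^I=ab$ with monomials $a,b$ of degree at most $k$. Then
\[
2(1\pm x^I)=(a\pm b)^2+(1-a)^2+(1-b)^2 .
\]
The polynomial $\|h\|_1-h$ is a nonnegative combination of the polynomials $1\pm x^I$.
\end{proof}

Let $\Delta_a$ be the set of positive semidefinite (PSD) matrices of order $a$ and trace one.

\begin{lemma}\cite[Thm.~4.3.13]{GLS88}\label{lem:gls}
Given a convex quadratic function $\varphi$ with rational coefficients and a rational $\xi>0$, one can compute in polynomial time a rational $Z\in\Delta_a$ with $\varphi(Z)\leq\min_{\Delta_a}\varphi+\xi$.
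\end{lemma}

The cited theorem applies because membership in $\Delta_a$ is easy to test and, inside the hyperplane of trace one, $\Delta_a$ lies between the balls of radii $1/a$ and $1$ around $I/a$. The nearly feasible point that it returns becomes feasible when moved slightly towards $I/a$.

\begin{lemma}\cite[Prop.~1.39]{LLL82}\label{lem:lll}
Given $v\in\mathbb{Q}^a$ and a rational $0<\delta<1$, one can compute in polynomial time $p\in\Z^a$ and an integer $q$ with $1\leq q\leq 2^{a(a+1)/4}\delta^{-a}$ and $\|p-qv\|_\infty\leq\delta$.
\end{lemma}

\section{The Kernel of the Moment Matrix}\label{sec:kernel}

In this section $M$ is any symmetric matrix of order $s$ whose entries are vectors in $\Z^r$. The notation $M(y)$, $\ip{Z}{M}$, $p^\top Mp$ and $Mp$ keeps its meaning. The principal submatrix with index set $J$ is denoted by $M_J$.

We start with an effective form of Gordan's theorem of the alternative.

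\begin{lemma}\label{lem:alt}
Let $B$ be a symmetric matrix of order $a\geq1$ with entries in $\mathbb{Q}^r$, let $E\subseteq\R^r$ be the span of given rational vectors, and let $\eta>0$ be rational. In polynomial time one can compute either
\begin{enumerate}
\item[(i)] a rational $y\perp E$ with $B(y)\succ0$, or
\item[(ii)] a rational $Z\in\Delta_a$ and a rational $e\in E$ with $\|\ip{Z}{B}-e\|_2\leq\eta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $w(Z)$ be the orthogonal projection of $\ip{Z}{B}$ onto $E^\perp$. This is a rational linear map. Put $R=\eta+\sum_{i,j}\|B_{ij}\|_1$, so that $\|w(Z)\|_2\leq R$ on $\Delta_a$. By Lemma~\ref{lem:gls}, compute $Z\in\Delta_a$ that minimizes $\|w(Z)\|_2^2$ up to an error $\eta^4/(4R^2)$, and let $y=w(Z)$. If $\|y\|_2\leq\eta$, we have (ii) with $e=\ip{Z}{B}-y$.

Otherwise we claim that (i) holds. Suppose that $u^\top B(y)u\leq0$ for a unit vector $u$, and let $y'=w(uu^\top)$. Since $y\perp E$, we have $y^\top y'=u^\top B(y)u\leq0$. For $\theta=\eta^2/(2R^2)$ this gives
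\[
\|(1-\theta)y+\theta y'\|_2^2\leq\|y\|_2^2-2\theta\eta^2+2\theta^2R^2=\|y\|_2^2-\frac{\eta^4}{2R^2}.
\]
The vector on the left is the image of $(1-\theta)Z+\theta uu^\top\in\Delta_a$, which contradicts the choice of $Z$.
\end{proof}

\subsection{Rounding an approximate kernel vector}

Fix an integer $\Gamma\geq1$. We call $y$ a \emph{short point} if $y\in\Z^r$, $\|y\|_\infty\leq\Gamma$ and $M(y)\succeq0$. Put
\begin{equation}\label{eq:param}
W=1+\sum_{i,j}\|M_{ij}\|_1,\qquad \delta=\frac1{3W\Gamma},\qquad Q=2^{s^2}\delta^{-s},\qquad \eta=\frac1{8rsQ^2\Gamma}.
\end{equation}
The bit size of these numbers is polynomial in the encoding length of $M$ and $\Gamma$.

\begin{lemma}\label{lem:round}
Let $J\neq\varnothing$, and let $Z,e$ be as in Lemma~\ref{lem:alt}(ii) for $B=M_J$, a subspace $E$, and $\eta$ from~\eqref{eq:param}. In polynomial time one can compute a nonzero $p\in\Z^s$, supported on $J$ and with $\|p\|_\infty\leq Q$, and a rational identity
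\begin{equation}\label{eq:cert}
p^\top Mp+\ip{X}{M}=\rho+e',\qquad X\succeq0,\quad e'\in E,\quad\|\rho\|_1\leq\frac1{2\Gamma}.
\end{equation}
Every short point $y\perp E$ satisfies $M(y)p=0$.
\end{lemma}
\begin{proof}
We extend vectors and matrices indexed by $J$ with zeros. Let $w=\ip{Z}{M}-e$, so that $\|w\|_1\leq r\eta$. Let $Z_{jj}\geq1/s$ be a largest diagonal entry of $Z$, and let $v$ be the $j$-th column of $Z$ divided by $Z_{jj}$. Since $Z\succeq0$, we have $v_j=1$ and $\|v\|_\infty\leq1$, and the Schur complement $Z'=Z-Z_{jj}vv^\top$ is PSD.

Apply Lemma~\ref{lem:lll} to the coordinates of $v$ in $J$. We get $1\leq q\leq Q$ and an integer vector $p=qv+d$, supported on $J$, with $\|d\|_\infty\leq\delta<1$. By integrality, $p_j=q\neq0$ and $\|p\|_\infty\leq q$.

Let $c=2q^2/Z_{jj}\leq2sQ^2$. By the parallelogram law,
\begin{align*}
p^\top Mp+(qv-d)^\top M(qv-d)&=2q^2\,v^\top Mv+2\,d^\top Md\\
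&=c\,\big(w+e-\ip{Z'}{M}\big)+2\,d^\top Md .
\end{align*}
This is~\eqref{eq:cert} with $X=(qv-d)(qv-d)^\top+cZ'$, $e'=ce$ and $\rho=cw+2d^\top Md$. Indeed,
\[
\|\rho\|_1\leq2sQ^2r\eta+2\delta^2W\leq\frac1{4\Gamma}+\frac2{9\Gamma}<\frac1{2\Gamma}.
\]
If $y\perp E$ is a short point, then~\eqref{eq:cert} gives $0\leq p^\top M(y)p\leq\rho^\top y\leq1/2$. The number $p^\top M(y)p$ is an integer, so it is zero. As $M(y)$ is PSD, $M(y)p=0$.
\end{proof}

\begin{theorem}\label{th:kernel}
Given $M$ and $\Gamma$, one can compute in time polynomial in their encoding length linearly independent vectors $p^{1},\dots,p^{a}\in\Z^s$, a set $J$ of $s-a$ indices, and a rational $y^*$ with the following properties. Here $E_i$ is the span of the entries of $Mp^{1},\dots,Mp^{i}$, $E_0=\{0\}$, and $E=E_a$.
\begin{enumerate}
\item[(a)] Each $p^{i}$ comes with an identity~\eqref{eq:cert} in which $e'\in E_{i-1}$. Every short point is orthogonal to $E$.
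\item[(b)] For every $y\perp E$, the matrix $M(y)$ is congruent to $M_J(y)\oplus0$.
\item[(c)] $y^*\perp E$, and $M_J(y^*)\succ0$ if $J\neq\varnothing$.
\end{enumerate}
\end{theorem}
\begin{proof}
Start with $i=0$ and with $J$ equal to the set of all indices, and repeat the following steps.
\begin{enumerate}
\item If $J=\varnothing$, stop with $y^*=0$.
\item Apply Lemma~\ref{lem:alt} to $M_J$, $E_i$ and $\eta$. In case (i), stop with the vector found as $y^*$.
\item In case (ii), let $p^{i+1}$ be the vector given by Lemma~\ref{lem:round}. Delete from $J$ one index at which $p^{i+1}$ is nonzero, and increase $i$ by one.
\end{enumerate}
There are at most $s+1$ iterations. The only data passed from one iteration to the next are $J$ and the vectors $p^{i}$, whose entries are bounded by $Q$. Since $Q$ and $\eta$ were fixed in advance, the bit sizes do not accumulate, and the running time is polynomial.

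Property (c) is the stopping condition. The condition $y\perp E_i$ says that $M(y)p^{1}=\dots=M(y)p^{i}=0$, so (a) follows from Lemma~\ref{lem:round} by induction on $i$.

For (b), note that $p^{i}$ is nonzero at the $i$-th deleted index and zero at those deleted before. Hence the unit vectors indexed by $J$ and the vectors $p^{1},\dots,p^{a}$ form a basis of $\R^s$. If $y\perp E$, then the quadratic form $M(y)$ has the matrix $M_J(y)\oplus0$ in this basis.
\end{proof}

The \emph{bit size} of a rational vector is the total length of its numerators and denominators.

\begin{corollary}\label{cor:sdp}
Given integer symmetric matrices $A_0,\dots,A_t$ and an integer $b$, one can, in time polynomial in $b$ and the encoding length of the matrices, either find a rational $z$ with $A_0+\sum_iz_iA_i\succeq0$, or conclude that there is no such $z$ of bit size at most $b$.
\end{corollary}
\begin{proof}
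Apply Theorem~\ref{th:kernel} to $M(y)=(y_0)\oplus\sum_{i=0}^ty_iA_i$ and $\Gamma=2^b$. By (b) and (c), $M(y^*)$ is PSD and its kernel is spanned by $p^{1},\dots,p^{a}$. If $y^*_0>0$, return $z_i=y_i^*/y_0^*$. If $y_0^*=0$, then the first unit vector is in this kernel. By (a) it is in the kernel of $M(y)$ for every short point $y$, so all short points have $y_0=0$. But a solution $z$ of bit size at most $b$ gives a short point with $y_0>0$, by clearing the denominators of $(1,z)$.
\end{proof}

\section{The Lasserre hierarchy in polynomial time}

We now return to the matrix $M$ of the Lasserre relaxation. We first treat problem~\eqref{eq:problem}, then give two applications, and finally consider real variables.

\subsection{Problems with $0/1$ variables}

\begin{definition}
A \emph{rounding step} takes a set $H$, a vector $p\in\Z^s$ and a rational SoS proof from $H$ of
\[
\frac12-\sum_{\ell=0}^m g_\ell\, p_\ell^2\geq0 ,
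\]
and adds to $H$ the polynomials $x^Ig_\ell\, p_\ell$ for all $\ell$ and $I\in\PS_{t_\ell}$. A \emph{proof with rounding} is a sequence of rounding steps starting from $H=\varnothing$, followed by a rational SoS proof from the final set $H$.
\end{definition}

The rule is sound. At a feasible point where $H$ vanishes, the terms $g_\ell p_\ell^2$ are nonnegative integers with sum at most $1/2$, so the new polynomials vanish too. Proofs with rounding can be checked in polynomial time, and all their polynomials have degree at most $2k$.

\begin{theorem}\label{th:face}
Given $\Prob$, $k$ and an integer $\Gamma\geq1$, one can compute in polynomial time a sequence of at most $s$ rounding steps, producing a set $H$, and a set $J$ of indices such that
\[
\Face=\{y\in\LAS_k(\Prob)\mid L_y(h)=0\text{ for all }h\in H\}
\]
is a (possibly empty) face of $\LAS_k(\Prob)$ with the following properties.
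\begin{enumerate}
\item $\Face$ contains $y^x$ for every feasible solution $x$ of $\Prob$. More generally, it contains every point of $\LAS_k(\Prob)$ whose entries have a common denominator at most $\Gamma$.
\item If $J=\varnothing$, then $1\in\spn H$, and so $\Prob$ is infeasible.
\item If $J\neq\varnothing$, then $\Face=\{y\mid y_\varnothing=1,\ y\perp H,\ M_J(y)\succeq0\}$, and the algorithm returns a rational $y^*\in\Face$ with $M_J(y^*)\succ0$.
\end{enumerate}
The set $H$ does not depend on the objective function.
\end{theorem}
\begin{proof}
Apply Theorem~\ref{th:kernel}, and let $H$ consist of the entries of $Mp^{1},\dots,Mp^{a}$, so that $\spn H=E$. The identity~\eqref{eq:cert} for $p=p^{i}$ can be written as
\[
\tfrac12-p^\top Mp=\ip{X}{M}+\big(\tfrac12-\rho\big)-e' .
\]
Since $\|\rho\|_1\leq1/2$, Lemma~\ref{lem:small} turns it into a rational SoS proof from the polynomials added earlier. By~\eqref{eq:forms} this is a rounding step. The set $\Face$ is a face because it is obtained by making the valid inequalities $(p^{i})^\top M(y)p^{i}\geq0$ tight.

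If $y\in\LAS_k(\Prob)$ has a common denominator $b\leq\Gamma$, then $by$ is a short point by Lemma~\ref{lem:small}, so $y\perp E$. The vectors $y^x$ have $b=1$. This proves the first property.

If $J=\varnothing$, then $M(y)=0$ for all $y\perp E$, so every entry of $M$ lies in $E$. One of the entries is the polynomial $1$.

If $J\neq\varnothing$, the description of $\Face$ follows from Theorem~\ref{th:kernel}(b). Moreover $M(y^*)\succeq0$ and $y^*\neq0$, so $y^*_\varnothing>0$ by Lemma~\ref{lem:small}. We divide $y^*$ by this number.
\end{proof}

\begin{theorem}\label{th:opt}
Suppose that $J\neq\varnothing$ in Theorem~\ref{th:face}. Given a rational polynomial $h$ of degree at most $2k$ and a rational $0<\eps\leq1$, one can compute in polynomial time a rational $y\in\Face$, a rational $\gamma$, and a rational SoS proof of $h-\gamma\geq0$ from $H$, such that $L_y(h)\leq\gamma+\eps$.
\end{theorem}
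\begin{proof}
Let $A=M_J(y^*)$ and $\lambda=\min\{1,\det A/(\tr A)^{|J|-1}\}$. Then $\lambda>0$ has polynomial bit size and $A\succeq\lambda I$. Put $F=\|h\|_1+1$ and $\omega=\eps\lambda/(12F)$.

For a rational $\beta\in[-F,F]$, apply Lemma~\ref{lem:alt} to $B=M_J\oplus(\beta-h)$ and $E=\spn H$, with accuracy $\omega/r$. In case (i) we get $y\perp H$ with $M_J(y)\succ0$ and $L_y(\beta-h)>0$. As in the previous proof $y_\varnothing>0$, and scaling gives a point of $\Face$ with $L_y(h)<\beta$.

In case (ii) we get $Z_1\succeq0$ and $z\geq0$ with $\tr Z_1+z=1$, and $e\in E$, such that
\[
w=\ip{Z_1}{M_J}+z(\beta-h)-e
\]
satisfies $\|w\|_1\leq\omega$. Apply $L_{y^*}$ and use $\|y^*\|_\infty\leq1$. This gives
\[
\omega\geq\lambda(1-z)-2Fz\geq\lambda-3Fz ,
\]
so $z\geq\lambda/(6F)$ and $\omega/z\leq\eps/2$. Now
\[
h-\beta+\frac\omega z=\frac1z\Big(\ip{Z_1}{M_J}+(\omega-w)-e\Big),
\]
and by Lemma~\ref{lem:small} we obtain a rational SoS proof of $h-\beta+\eps/2\geq0$ from $H$.

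We finish by bisection. We maintain $\beta_0<\beta_1$, a proof of $h-\beta_0+\eps/2\geq0$, and a point $y\in\Face$ with $L_y(h)<\beta_1$. Initially $\beta_0=-F$ and $\beta_1=F$, with the proof from Lemma~\ref{lem:small} and the point $y^*$. After $O(\log(F/\eps))$ steps we have $\beta_1-\beta_0\leq\eps/2$, and we take $\gamma=\beta_0-\eps/2$.
\end{proof}

For $h=f$ and a feasible problem, the certified bound satisfies
\[
\val_k(\Prob)-\eps\leq\gamma\leq\opt(\Prob).
\]
If the relaxation has an $\eps$-optimal point with denominator at most $\Gamma$, then also $\gamma\leq\val_k(\Prob)+\eps$. So we solve the original relaxation whenever it has a near-optimal solution that can be written down in polynomial space.

In the next two corollaries we take $\Gamma=1$.

\begin{corollary}\label{cor:auto}
(Automatizability) If the constraints of $\Prob$ have an SoS refutation of degree $2k$ with real coefficients, then a refutation with rounding can be found in polynomial time. If a rational inequality $h\geq0$ has an SoS proof of degree $2k$ with real coefficients, then a proof with rounding of $h+\eps\geq0$ can be found in time polynomial in the input and $\log(1/\eps)$.
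\end{corollary}
\begin{proof}
If there is a refutation, then $\LAS_k(\Prob)$ is empty. Hence $J=\varnothing$ and $-1\in\spn H$. For the second claim, if $J\neq\varnothing$ we apply Theorem~\ref{th:opt}. Since $L_y(h)\geq0$, we get $\gamma\geq-\eps$. If $J=\varnothing$, then all constants are in $\spn H$, and it suffices to prove $h+\|h\|_1\geq0$ by Lemma~\ref{lem:small}.
\end{proof}

The additive error can be removed from the comparison with the integral optimum.

\begin{corollary}\label{cor:exact}
If $\Prob$ is feasible, one can compute in polynomial time a rational $y\in\LAS_k(\Prob)$ and an integer $\beta$ with
\[
\val_k(\Prob)\leq L_y(f)\leq\beta\leq\opt(\Prob).
\]
\end{corollary}
\begin{proof}
For an integer $\beta$, run the algorithm of Theorem~\ref{th:face} with the additional constraint $\beta-f\geq0$. It either returns $y\in\LAS_k(\Prob)$ with $L_y(f)\leq\beta$, or proves that $\opt(\Prob)>\beta$. We know that $\opt(\Prob)>-\|f\|_1-1$, and for $\beta=\|f\|_1$ the algorithm must return a point. Bisection finds $\beta$ such that a point is returned at $\beta$ and $\opt(\Prob)>\beta-1$. The optimum is an integer, so it is at least $\beta$.
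\end{proof}

\subsection{Example applications}

\subsubsection{Approximation algorithms}

Suppose that a polynomial-time procedure turns every rational $y\in\LAS_k(\Prob)$ into a feasible $x$ with $f(x)\leq\alpha L_y(f)$, where $\alpha\geq1$. Applied to the point from Corollary~\ref{cor:exact}, it gives $f(x)\leq\alpha\opt(\Prob)$. Maximization is symmetric. The point is exactly feasible, so the procedure may condition on events of arbitrarily small positive probability, and it may use exact statements such as the decomposition theorem of~\cite{KMN11}. No analysis of numerical errors is needed.

\subsubsection{Promise constraint satisfaction}

Let $\mathbf A$ and $\mathbf B$ be finite relational structures with a homomorphism $\mathbf A\to\mathbf B$. The problem $\mathrm{PCSP}(\mathbf A,\mathbf B)$ asks us to distinguish structures $\mathbf X$ with $\mathbf X\to\mathbf A$ from those with $\mathbf X\not\to\mathbf B$. The homomorphisms $\mathbf X\to\mathbf A$ are the solutions of a $0/1$ problem $\Prob_{\mathbf X}$. It has variables $x_{v,a}$, the equations $\sum_ax_{v,a}=1$, and an equation $\prod_ix_{v_i,a_i}=0$ for each assignment that violates a constraint. Level $k$ \emph{solves} the problem if $\LAS_k(\Prob_{\mathbf X})\neq\varnothing$ implies $\mathbf X\to\mathbf B$. This notion, studied in~\cite{BGS23,CZ23}, refers to exact feasibility of an SDP, so it does not by itself provide an algorithm.

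\begin{corollary}\label{cor:pcsp}
If some level of the hierarchy solves $\mathrm{PCSP}(\mathbf A,\mathbf B)$, then the problem is in P.
\end{corollary}
\begin{proof}
Run the algorithm of Theorem~\ref{th:face} on $\Prob_{\mathbf X}$. If it returns a point, then $\mathbf X\to\mathbf B$. Otherwise $\mathbf X\not\to\mathbf A$.
\end{proof}

\subsection{Problems with real variables}

For a system of polynomial inequalities over $\R^n$, the relaxation and the SoS proofs are defined as before, using all monomials of degree at most $2k$ and no reduction. Integrality can then be replaced by the existence of a short rational solution.

\begin{corollary}\label{cor:real}
Consider a system of integer polynomial inequalities of degree at most $2k$ over $\R^n$.
\begin{enumerate}
\item If it has a rational solution of bit size $b$, then a rational point of its level $k$ relaxation can be found in time polynomial in $b$ and the size of the relaxation.
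\item If $h\geq0$ has a rational SoS proof of degree $2k$ and bit size $b$, then such a proof can be found in time polynomial in $b$, the length of $h$ and the size of the relaxation.
\end{enumerate}
\end{corollary}
\begin{proof}
Both $\{y\mid L_y(1)=1,\ M(y)\succeq0\}$ and $\{Z\succeq0\mid\ip{Z}{M}=h\}$ are solution sets of linear matrix inequalities, with each equation written as two blocks of order one. The first set contains the vector of monomials of the given solution, which has bit size $O(rkb)$. The second contains the given proof. Apply Corollary~\ref{cor:sdp}, doubling the bound until a point is found.
\end{proof}

The second statement needs neither an additive error nor a rounding step, and its proof applies equally to $0/1$ variables.

\section{The hardest formulations for computing the value}

Theorem~\ref{th:face} may discard a part of the relaxation that has no short rational points. We now show that looking into this part is as hard as solving arbitrary SDPs exactly.

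The \emph{semidefinite feasibility} problem (SDF) asks, for integer symmetric matrices $A_i$ and integers $b_i$, whether some $X\succeq0$ satisfies $\ip{A_i}{X}=b_i$ for all $i$. It is not known to be in NP, and it is at least as hard as comparing numbers given by arithmetic circuits~\cite{TV08}. We use two known facts.

\begin{lemma}\cite{PK97}\label{lem:pk}
There is a polynomial $\pi$ such that every feasible instance of SDF of encoding length $b$ has a solution with $\tr X\leq2^{2^{\pi(b)}}$.
\end{lemma}

\begin{lemma}\cite{Grigoriev01}\label{lem:knap}
Let $K\geq4$ and $T=x_1+\dots+x_{4K}-2K$. For every real $\tau\in[-1,1]$ there is a linear functional $L$ on the multilinear polynomials of degree at most $2K$ such that $L(1)=1$, $L(p^2)\geq0$ when $\deg p\leq K$, and $L((T-\tau)p)=0$ when $\deg p<2K$.
\end{lemma}

\begin{theorem}\label{th:hard}
Given an instance of SDF of length $b$ and an integer $\kappa\geq2$, one can construct in time polynomial in $b$ and $\kappa$ a $0/1$ linear program $\Prob$ with $n\leq\kappa^2b^{O(1)}$ variables such that:
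\begin{enumerate}
\item if the instance is feasible, then $\LAS_\kappa(\Prob)\neq\varnothing$;
\item if the instance is infeasible, then $\LAS_2(\Prob)=\varnothing$.
\end{enumerate}
In particular, for every fixed $\alpha<1/2$ we may take $\kappa\geq n^\alpha$.
\end{theorem}
\begin{proof}
Let $D=\pi(b)$. Consider the following quadratic system in a real square matrix $Y$ and real numbers $z_0,\dots,z_D$:
\begin{equation}\label{eq:quad}
2z_0=1,\qquad z_{j+1}\geq z_j^2\quad(0\leq j<D),\qquad \ip{A_i}{YY^\top}=b_iz_D\quad\text{for all }i .
\end{equation}
We drop equations of the form $0=0$. Let $\nu$ be the number of real variables and $K=2\kappa$. Replace the $c$-th real variable by the linear form $T_c$ of Lemma~\ref{lem:knap} in its own group of $4K$ binary variables. Reduce the constraints using $x_i^2=x_i$, and replace each product $x_ix_j$ by a new binary variable $u_{ij}$. Finally, add the constraints
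\begin{equation}\label{eq:link}
x_i-u_{ij}\geq0,\qquad x_j-u_{ij}\geq0,\qquad u_{ij}-x_i-x_j+1\geq0 .
\end{equation}
The result is a $0/1$ linear program $\Prob$ with at most $(8\kappa\nu)^2$ variables.

Suppose that the instance is feasible, and take $X$ as in Lemma~\ref{lem:pk}. Then $z_j=2^{-2^j}$ and $Y=(z_DX)^{1/2}$ give a solution $\tau\in[-1,1]^\nu$ of~\eqref{eq:quad}. Let $L$ be the product of the functionals of Lemma~\ref{lem:knap} for $\tau_1,\dots,\tau_\nu$, on polynomials of total degree at most $2K$. Its moment matrix is a principal submatrix of a Kronecker product of PSD matrices, so $L(p^2)\geq0$ when $\deg p\leq K$. For a quadratic $\phi$, the difference $\phi(T)-\phi(\tau)$ is a combination of the $T_c-\tau_c$ with affine multipliers. Hence
\begin{equation}\label{eq:eval}
L(\phi(T)\,p)=\phi(\tau)L(p)\qquad\text{when }\deg p\leq2K-2 .
\end{equation}
Extend $L$ to the variables $u_{ij}$ by substituting $x_ix_j$, which at most doubles degrees. The moment matrix of level $\kappa$ is then PSD. The multipliers of the linear constraints become squares $p^2$ with $\deg p\leq K-2$. For the constraints coming from~\eqref{eq:quad}, the required inequalities follow from~\eqref{eq:eval}. Each constraint in~\eqref{eq:link} becomes a quadratic $g$ with $g^2=g$, so $L(gp^2)=L((gp)^2)\geq0$. Thus $\LAS_\kappa(\Prob)\neq\varnothing$.

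Conversely, let $y\in\LAS_2(\Prob)$, and write $L=L_y$ and $u=u_{ij}$. Multiplying the first constraint of~\eqref{eq:link} by the square $1-x_i$ gives $L((1-x_i)u)\leq0$. Since $(1-x_i)u$ is its own square, $L(ux_i)=L(u)$. In the same way $L(ux_j)=L(u)$. Multiplying the first constraint by $x_j$ and the third by $x_i$ now gives $L(x_ix_j)\geq L(u)\geq L(x_ix_j)$. So $L$ satisfies the constraints~\eqref{eq:quad} in expectation, where each real variable stands for its linear form. In particular $L(z_0)=1/2$ and
\[
L(z_{j+1})\geq L(z_j^2)\geq L(z_j)^2 ,
\]
whence $L(z_D)>0$. The matrix $X=L(YY^\top)/L(z_D)$ is PSD, because $v^\top YY^\top v$ is a sum of squares of affine functions for every $v$. It satisfies $\ip{A_i}{X}=b_i$, so the instance is feasible.

For the last claim, take $\kappa\geq(8\nu)^{2\alpha/(1-2\alpha)}$.
\end{proof}

\begin{corollary}\label{cor:equiv}
For every fixed $k\geq3$ the following are equivalent.
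\begin{enumerate}
\item SDF is in P.
\item For $0/1$ linear programs, one can decide in polynomial time whether $\LAS_k(\Prob)=\varnothing$.
\item For feasible $0/1$ linear programs, one can approximate $\val_k(\Prob)$ within an additive error $1/3$ in polynomial time.
\end{enumerate}
\end{corollary}
\begin{proof}
Deciding whether $\LAS_k(\Prob)$ has a point, or a point with $L_y(f)\leq\beta$, is an instance of SDF. So the first statement implies the second and, by bisection, the third. The second implies the first by Theorem~\ref{th:hard} with $\kappa=k$.

To see that the third implies the first, take the program $\Prob$ of Theorem~\ref{th:hard} with $\kappa=k$. Form a program $\Prob'$ by adding a binary variable $z$, replacing each constraint $g\geq0$ by $g+\|g\|_1z\geq0$, and minimizing $z$. It is feasible with $z=1$. If $\LAS_k(\Prob)\neq\varnothing$, then setting $z=0$ shows that $\val_k(\Prob')=0$. If some $y\in\LAS_k(\Prob')$ has $L_y(z)<1$, then $h\mapsto L_y((1-z)h)/L_y(1-z)$ defines a point of $\LAS_{k-1}(\Prob)$, and hence of $\LAS_2(\Prob)$. So $\val_k(\Prob')$ is $0$ for feasible instances of SDF and $1$ for infeasible ones.
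\end{proof}

\begin{remark}
The program $\Prob$ of Theorem~\ref{th:hard} never has an integral solution, because of the constraint $2z_0=1$. The algorithm of Theorem~\ref{th:face} is therefore free to declare it infeasible in both cases. The hardness concerns only points of the relaxation that no algorithm for the $0/1$ problem needs to keep.
\end{remark}

\end{document}
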